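\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{ass}[subsubsection]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\divi}{div}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\fkd}{\mathfrak{d}}

\title{Limits of recursive towers of function fields and invariant differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

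\begin{document}

\begin{abstract}
We prove that a recursive tower of function fields over a prime field $\Fp$ has limit at most $2-2/p$. Over any finite field we prove that the limit is a rational number, so that no recursive tower attains the Drinfeld--Vl\u{a}du\c{t} bound over a field of non-square order. The main ingredient is a pluricanonical form, invariant under the recursion, which plays the role of the Hasse invariant. To construct it we establish three expected properties of good recursive towers: the ramification locus is finite, the ramification is bounded, and some rational place splits completely.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main Theorem}
Recursive towers are the main source of explicit curves of large genus with many points over a finite field. We show that every good tower of this kind has the same shape as a tower of modular curves. It has finitely many ``cusps and elliptic points'', a ``supersingular locus'' and a ``Hasse invariant''. This places strong restrictions on how good such a tower can be.

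Let $q$ be a power of a prime $p$. A \emph{tower} over $\Fq$ is a sequence $\calF=(F_0\subsetneq F_1\subsetneq\cdots)$ of function fields in one variable with full constant field $\Fq$, such that each $F_{n+1}/F_n$ is finite and separable and the genus $g(F_n)$ tends to infinity. If $N(F_n)$ is the number of rational places of $F_n$, the \emph{limit} of the tower is
$$\lambda(\calF)=\lim_{n\to\infty}\frac{N(F_n)}{g(F_n)},$$
and $\calF$ is \emph{good} if $\lambda(\calF)>0$. The limit is a lower bound for Ihara's constant $A(q)$, the limit superior of $N/g$ over all function fields over $\Fq$. By \cite{DV} we have $A(q)\leq\sqrt q-1$.

\begin{defn}\label{def:recursive}
The tower $\calF$ is \emph{recursive} if the field $F=\bigcup_nF_n$ has an $\Fq$-algebra endomorphism $\sigma$, called the \emph{shift}, such that $F_{n+1}=F_n\cdot\sigma(F_n)$ for all $n\geq0$.
\end{defn}

The usual example, which goes back to Garcia--Stichtenoth \cite{GS95}, is
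$$F_n=\Fq(x_0,\dotsc,x_n),\qquad f(x_n,x_{n+1})=0,$$
where $f\in\Fq[X,Y]$ is a fixed polynomial and $f(x_n,Y)$ is irreducible over $F_n$ for all $n$. The shift is then $x_i\mapsto x_{i+1}$. Definition \ref{def:recursive} also allows $F_0$ to have any genus, and it allows recursions involving any fixed number of previous terms. We make no tameness or Galois assumption.

\begin{thm}\label{thm:main}
Let $\calF$ be a recursive tower over $\Fq$.

(1) The limit $\lambda(\calF)$ is a rational number. In particular $\lambda(\calF)<\sqrt q-1$ if $q$ is not a square.

(2) If $q=p$ is prime, then $\lambda(\calF)\leq 2-2/p$.
\end{thm}

Recursive towers attain $\sqrt q-1$ when $q$ is a square \cite{GS95}. Over prime fields they have been much less successful. Lenstra \cite{Len} showed that one standard construction cannot work there, and the first good examples were found by Bassa--Ritzenthaler \cite{BR}. On the other hand, Serre's class field towers give $A(p)\geq c\log p$ for an absolute constant $c>0$, see \cite[\S2.1]{Be22}. Thus part (2) shows that for large $p$ recursive towers cannot come close to Ihara's constant.

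Part (2) is a special case of the following statement, valid over any finite field.

\begin{thm}\label{thm:inequality}
Let $\calF$ be a good recursive tower over $\Fq$ and put $\alpha=1+2/\lambda(\calF)$. Then $\alpha$ is a rational number whose denominator is prime to $p$. If $j\in\{1,\dotsc,p\}$ is defined by $j\equiv-\alpha \bmod p$, then
$$\alpha\geq j+\frac{p}{q-1}.$$
\end{thm}

Since $j\geq1$, we obtain $\lambda(\calF)\leq2(q-1)/p$, which for $q=p$ is Theorem \ref{thm:main} (2). We also see that $\lambda(\calF)\geq2$ forces $j=1$. For odd $p$ this means $\lambda(\calF)\equiv-1\bmod p$, a congruence visibly satisfied by $\sqrt q-1$ for square $q$.

These results rest on the following structure theorem. The finiteness of the ramification locus, the boundedness of the ramification and the existence of a completely split rational place are all recorded as open problems in Beelen's survey \cite[\S3.1]{Be22}.

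\begin{thm}\label{thm:structure}
Let $\calF$ be a good recursive tower over $\Fq$.

(1) Only finitely many places of $F_0$ ramify in $\calF$.

(2) There is a constant $b$ such that, for all $n$ and all places $Q$ of $F_n$, the different exponent of $Q$ over $F_0$ is at most $b$ times its ramification index.

(3) Among the rational places of $F_n$, the proportion which split completely in $F_m$ for every $m>n$ tends to $1$ as $n\to\infty$. In particular such places exist.
\end{thm}

\begin{rem}
Building on \cite{Be04}, Beelen--Garcia--Stichtenoth proved the existence of a completely split place under additional hypotheses on the places above the ramification locus; see \cite[\S3.1]{Be22}. In \cite{BGS} they compared the ramification locus of a tower with that of the tower obtained by reversing the recursion. Our proof of (1) and (2) is a quantitative comparison of the same kind. General towers behave quite differently: Duursma--Poonen--Zieve \cite{DPZ} construct one with $g(F_n)/[F_n:F_0]$ bounded in which every place ramifies.
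\end{rem}

\begin{rem}
The algebraic geometry codes attached to a tower give the line $R+\delta=1-1/\lambda(\calF)$ of \cite{TVZ}. This line crosses the Gilbert--Varshamov curve exactly when $1/\lambda(\calF)<\log_q(2-1/q)$. By Theorem \ref{thm:main} (2), this never happens for a recursive tower over a prime field.
\end{rem}

\begin{rem}
The bound $2(q-1)/p$ is smaller than $\sqrt q-1$ only when $q=p\geq11$, and we do not address its sharpness. Some authors allow $f(x_n,Y)$ to be reducible and choose an arbitrary factor at each step. Our results apply to such a tower when the choices are compatible with a shift, and we make no claim otherwise.
\end{rem}

\subsection{Proof of main result and the invariant differential}
Let $X_n$ be the curve attached to $F_n$. The inclusion and the shift give two degeneracy maps $\pi_1,\pi_2:X_n\to X_0$, and we may think of a point of $X_n$ as a path of length $n$ in $X_0$. In a good tower the maps $X_{n+1}\to X_n$ are asymptotically unramified. So the ramification along \emph{any} path leaving a point must already be present along \emph{most} long paths arriving at it. The total amount of the latter is controlled by the genus, and this gives Theorem \ref{thm:structure} (1) and (2). The same argument produces a divisor $\Delta$ on $X_0$ such that the canonical divisor twisted by $\Delta$ has the same pullback under $\pi_1$ and $\pi_2$.

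The rational points produce a second divisor $D$, with $\pi_1^*D=\pi_2^*D$. Such a divisor is unique up to a scalar, and this implies that the limit is rational. Comparing $D$ with $\Delta$ gives a pluricanonical form $\Omega$ with $\pi_1^*\Omega=\pi_2^*\Omega$, whose order of vanishing along $D$ determines the limit.

Now consider the image of $X_n$ in $X_0\times X_0$. It has many branches through the points of $D\times D$. These are defined over $\Fq$ and preserve $\Omega$, which leaves few possibilities for their jets. They must therefore have high contact with one another, while their total contact is bounded by the Castelnuovo--Severi inequality. This comparison gives Theorem \ref{thm:inequality} when it is carried out on the cover on which $\Omega$ becomes a power of a $1$-form.

\begin{rem}
For modular curves, $D$ is the supersingular divisor, $\Omega$ is a power of the Hasse invariant, and the cover is essentially the Igusa curve. Intersection theory on $X_0\times X_0$ was applied to recursive towers by Hallouin--Perret \cite{HP}, who proved a uniqueness theorem for finite invariant sets. For \'etale correspondences, the relation between finite invariant sets and invariant pluricanonical forms is studied by Krishnamoorthy \cite{Kr}; see also \cite{Bel}. The argument of Lemma \ref{lem:invariant divisor} below is familiar from these works.
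\end{rem}

\subsection{Outline of paper}
In \S2 we normalize the tower and study invariant functions and divisors. In \S3 we bound the ramification. In \S4 we describe the split places, and complete the proofs of Theorem \ref{thm:structure} and Theorem \ref{thm:main} (1). In \S5 we construct $\Omega$ and prove Theorem \ref{thm:inequality}.

\subsection{Notations}
\begin{itemize}
\item $k$ is an algebraic closure of $\Fq$. A \emph{point} of a curve is a $k$-point, and a \emph{rational point} is an $\Fq$-point. Divisors are taken over $k$. We extend $\sigma$ to $Fk=F\otimes_{\Fq}k$ by linearity.
\item For a finite separable map $\phi$ of smooth curves and a point $P$ of its source, $e_\phi(P)$ is the ramification index and $\fkd_\phi(P)$ the different exponent. We put $\delta_\phi(P)=\fkd_\phi(P)/e_\phi(P)$ and $\Diff(\phi)=\sum_P\fkd_\phi(P)P$. Transitivity of the different reads
\begin{equation}\label{eq:transitivity}
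\delta_{\psi\circ\phi}(P)=\delta_\psi(\phi(P))+\frac{\delta_\phi(P)}{e_\psi(\phi(P))}.
\end{equation}
Since $\fkd_\phi\geq e_\phi-1$, we have $\delta_\phi(P)\geq1/2$ whenever $\phi$ is ramified at $P$.
\end{itemize}

\section{Recursive towers and correspondences}
This section translates Definition \ref{def:recursive} into geometry.

\subsection{Normalization}
We call a recursive tower \emph{normalized} if $d=[F_{n+1}:F_n]$ is independent of $n$ and every extension $F_{n+1}/\sigma(F_n)$ is separable.

\begin{lem}\label{lem:normalize}
Let $\calF$ be a recursive tower. There are integers $c\geq0$ and $l\geq1$ such that $(F_{c+ln})_{n\geq0}$, with a suitable shift, is a normalized recursive tower.
\end{lem}

\begin{proof}
We have $F_{n+2}=F_{n+1}\sigma(F_{n+1})$ and $\sigma(F_n)\subset F_{n+1}$. Hence $[F_{n+2}:F_{n+1}]\leq[F_{n+1}:F_n]$, and these degrees are eventually constant.

Let $p^r$ be the inseparable degree of $F_1/\sigma(F_0)$. The separable closure of $\sigma(F_0)$ in $F_1$ is $F_1^{p^r}$, and so its separable closure in $F$ is $F^{p^r}$. As $\sigma(F)/\sigma(F_0)$ is separable, we get $\sigma(F)\subset F^{p^r}$. Thus $\sigma_1(z)=\sigma(z)^{1/p^r}$ defines a ring endomorphism of $F$, and $F/\sigma_1(F_0)$ is separable. Since $F_{n+1}\cap F^{p^r}=F_{n+1}^{p^r}$, we have $\sigma(F_n)\subset\sigma_1(F_n)\subset F_{n+1}$, and therefore $F_{n+1}=F_n\sigma_1(F_n)$. Take $l=[\Fq:\Fp]$, so that $\sigma_1^l$ is $\Fq$-linear. For large $c$, the tower $(F_{c+ln})_n$ with shift $\sigma_1^l$ is normalized.
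\end{proof}

It is enough to prove the theorems of the introduction for such a subsequence. Indeed the limit is unchanged. Theorem \ref{thm:structure} (1) and (2) pass to the original tower by \eqref{eq:transitivity}, and the proportion in Theorem \ref{thm:structure} (3) is non-decreasing in $n$. All the statements are trivial or vacuous when the limit is $0$. We therefore make the following assumption for the rest of the paper.

\begin{ass}\label{ass:normalized}
The recursive tower $\calF$ is normalized and $\lambda=\lambda(\calF)>0$.
\end{ass}

For every $N\geq0$ the tower $(F_{N+n})_{n\geq0}$, with the same shift, also satisfies this assumption.

\subsection{Degeneracy maps}
Let $X_n$ be the smooth projective curve over $\Fq$ with function field $F_n$, and let $g_n$ be its genus. For $m\geq n$, the inclusion and $\sigma^{m-n}$ induce separable maps over $\Fq$
$$\pi_1,\pi_2:X_m\longrightarrow X_n.$$
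When the target is $X_0$, we abbreviate $e_{\pi_i},\fkd_{\pi_i},\delta_{\pi_i}$ to $e_i,\fkd_i,\delta_i$. The next lemma is well known, cf.\ \cite{GS00}.

\begin{lem}\label{lem:degrees}
Both maps $\pi_1,\pi_2:X_m\to X_n$ have degree $d^{m-n}$. The limits
$$\nu=\lim_n\frac{N(F_n)}{d^n},\qquad\gamma=\lim_n\frac{g_n-1}{d^n}$$
are positive and finite, and $\lambda=\nu/\gamma$.
\end{lem}

\begin{proof}
Let $d'=[F_1:\sigma(F_0)]$. Then $[F_{n+1}:\sigma(F_n)]=d'$ for all $n$. We have $N(F_{n+1})\leq\min(d,d')N(F_n)$, and Riemann--Hurwitz gives $g_{n+1}-1\geq\max(d,d')(g_n-1)$. Since $g_n\to\infty$ and $\lambda>0$, we must have $d=d'$. The first sequence in the statement is non-increasing. The second is non-decreasing and eventually positive. Their ratio tends to $\lambda>0$, which gives the rest.
\end{proof}

The field $F_{n+m}$ is generated by $F_n$ and $\sigma^n(F_m)$. Comparing degrees gives
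\begin{equation}\label{eq:tensor}
F_{n+m}\cong F_n\otimes_{\sigma^n,F_0}F_m .
\end{equation}
Thus $X_{n+m}$ is the normalization of $X_n\times_{\pi_2,X_0,\pi_1}X_m$. In particular, if $Q\in X_n$ and $R\in X_m$ satisfy $\pi_2(Q)=\pi_1(R)$ in $X_0$, there is a point $P\in X_{n+m}$ with $\pi_1(P)=Q$ and $\pi_2(P)=R$. We say that $P$ \emph{joins} $Q$ to $R$.

\subsection{Invariant functions and divisors}
A divisor $E$ on $X_0$ with real coefficients is \emph{invariant} if $\pi_1^*E=\pi_2^*E$ on $X_1$. The same equality then holds on every $X_n$.

\begin{lem}\label{lem:no core}
No non-constant element of $Fk$ is fixed by a positive power of $\sigma$.
\end{lem}

\begin{proof}
Suppose $\sigma^l(z)=z$ with $z\in F_Nk$ non-constant; we may take $N\geq l$. The fields $\sigma^{il}(F_Nk)$, for $i\geq0$, are isomorphic finite extensions of $k(z)$. They therefore generate a finite extension of $k(z)$. But they generate $Fk$.
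\end{proof}

\begin{lem}\label{lem:invariant divisor}
An invariant divisor of degree $0$ is zero. Hence the space of invariant divisors has dimension at most $1$.
\end{lem}

\begin{proof}
The conditions are linear equations with integer coefficients, so we may assume that the divisor is integral. Points of the Jacobian over $k$ are torsion, so we may assume that it is $\divi(z)$ with $z\in F_0k$. Then $\sigma(z)/z$ lies in $k^\times$ and is a root of unity. A power of $z$ is thus fixed by $\sigma$, and $z$ is constant by Lemma \ref{lem:no core}.
\end{proof}

\begin{lem}\label{lem:unbounded}
The degrees $[F_0\sigma^n(F_0):F_0]$, for $n\geq1$, are unbounded.
\end{lem}

\begin{proof}
By Lemma \ref{lem:degrees}, the field $F_0\sigma^n(F_0)$ has the same degree over $F_0$ as over $\sigma^n(F_0)$. Suppose this degree is bounded, and let $z\in F_0$ be non-constant. The irreducible polynomials over $\Fq$ relating $z$ and $\sigma^n(z)$ have bounded degree in both variables, so there are finitely many of them. Hence $\sigma^n(z)$ takes finitely many values. As $\sigma$ is injective, some positive power of $\sigma$ fixes $z$, contradicting Lemma \ref{lem:no core}.
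\end{proof}

\section{Ramification}
We now compare the ramification of the two degeneracy maps.

\subsection{The limiting different}
For $y\in X_0$ and $i=1,2$, set
$$a_{i,n}(y)=d^{-n}\sum_{\substack{Q\in X_n\\ \pi_i(Q)=y}}\fkd_i(Q).$$
This is the average of the numbers $\delta_i(Q)$ with weights $e_i(Q)/d^n$. By \eqref{eq:transitivity} it is non-decreasing in $n$; let $a_i(y)$ be its limit. By Riemann--Hurwitz and monotone convergence,
\begin{equation}\label{eq:total}
\sum_{y\in X_0}a_i(y)=2\gamma-(2g_0-2),\qquad i=1,2.
\end{equation}

\begin{prop}\label{prop:absorption}
For $y\in X_0$ we have $a_1(y)=a_2(y)$. Writing $\beta(y)$ for this number, we have for $i=1,2$
$$\beta(y)=\sup\{\delta_i(Q)\mid n\geq0,\ Q\in X_n,\ \pi_i(Q)=y\}.$$
\end{prop}

\begin{proof}
Let $s_i$ be the supremum. Clearly $a_i(y)\leq s_i$, so it suffices to prove $s_1\leq a_2(y)$ and $s_2\leq a_1(y)$.

Fix $R\in X_m$ with $\pi_1(R)=y$, and let $\phi$ be the map $\pi_1:X_{n+m}\to X_n$. For each $Q\in X_n$ with $\pi_2(Q)=y$, choose a point $P_Q$ joining $Q$ to $R$. The composite $\pi_2\circ\phi:X_{n+m}\to X_0$ also factors through $\pi_1:X_m\to X_0$. Applying \eqref{eq:transitivity} to both factorizations gives
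$$\delta_2(Q)+\frac{\delta_\phi(P_Q)}{e_2(Q)}\geq\delta_1(R).$$
Hence $\fkd_\phi(P_Q)\geq\delta_\phi(P_Q)\geq e_2(Q)\delta_1(R)-\fkd_2(Q)$. Summing over $Q$, we find
$$(2g_{n+m}-2)-d^m(2g_n-2)=\deg\Diff(\phi)\geq d^n\bigl(\delta_1(R)-a_{2,n}(y)\bigr).$$
As $n\to\infty$ the left side is $o(d^n)$, because $\gamma$ is finite. Thus $\delta_1(R)\leq a_2(y)$, which proves $s_1\leq a_2(y)$.

For the other inequality, fix $Q$, sum over $R\in X_m$, and use $\pi_2:X_{n+m}\to X_m$ with $m\to\infty$. The computation is identical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure} (1) and (2)]
Put $b=2\gamma-(2g_0-2)$. If $y\in X_0$ ramifies in the tower, then $\beta(y)\geq1/2$ by Proposition \ref{prop:absorption}. By \eqref{eq:total} there are at most $2b$ such points. Moreover $\delta_1(Q)\leq\beta(\pi_1(Q))\leq b$ for every $Q$.
\end{proof}

\subsection{Regular points}
Applying Proposition \ref{prop:absorption} to the tower which starts at $F_n$, we obtain numbers $\beta(Q)$ for $Q\in X_n$. Each is $0$ or at least $1/2$, and
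\begin{equation}\label{eq:total n}
\sum_{Q\in X_n}\beta(Q)=2\gamma d^n-(2g_n-2)=o(d^n).
\end{equation}

\begin{defn}
A point $Q\in X_n$ is \emph{regular} if $\beta(Q)=0$.
\end{defn}

By Proposition \ref{prop:absorption}, $Q$ is regular if and only if all the maps $\pi_1:X_m\to X_n$ are unramified over $Q$, and if and only if the same holds for $\pi_2$. A point lying over a regular point under either map is thus regular. By \eqref{eq:total n}, the number of non-regular points of $X_n$ is $o(d^n)$.

\begin{prop}\label{prop:Delta}
For $Q\in X_n$ and $i=1,2$, we have
\begin{equation}\label{eq:beta}
\beta(Q)=e_i(Q)\beta(\pi_i(Q))-\fkd_i(Q).
\end{equation}
In particular the real divisor $\Delta=\sum_{y\in X_0}\beta(y)y$ satisfies
\begin{equation}\label{eq:Delta}
\pi_1^*\Delta-\Diff(\pi_1)=\pi_2^*\Delta-\Diff(\pi_2)\quad\text{on }X_1.
\end{equation}
\end{prop}

\begin{proof}
Apply \eqref{eq:transitivity} to the points lying over $Q$ under $\pi_i$ and take the supremum. This gives $\beta(\pi_i(Q))\geq\delta_i(Q)+\beta(Q)/e_i(Q)$, so the left side of \eqref{eq:beta} is at most the right side. By \eqref{eq:total}, \eqref{eq:total n} and Riemann--Hurwitz, the two sides have the same sum over $Q\in X_n$. They are therefore equal.
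\end{proof}

\begin{lem}\label{lem:index}
Suppose that $y\in X_0$ is the image under $\pi_2$ of a regular point. Then there is an integer $\mu(y)$ with the following property. For $i=1,2$, all $n$, and all $Q\in X_n$ with $\pi_i(Q)=y$, we have $e_i(Q)\leq\mu(y)$, with equality if $Q$ is regular.
\end{lem}

\begin{proof}
Let $\pi_2(Q)=y=\pi_1(R)$ and let $P$ join $Q$ to $R$. If $Q$ is regular, then $P$ is unramified over $Q$, so $e_1(R)$ divides $e_2(Q)$. If $R$ is regular, then in the same way $e_2(Q)$ divides $e_1(R)$.

Fix a regular $Q_0$ with $\pi_2(Q_0)=y$ and put $\mu(y)=e_2(Q_0)$. The fiber $\pi_1^{-1}(y)\subset X_m$ has at least $d^m/\mu(y)$ points. For large $m$ it therefore contains a regular point $R_0$, and $e_1(R_0)=\mu(y)$. The lemma follows by comparing any $R$ with $Q_0$ and any $Q$ with $R_0$.
\end{proof}

\section{Split places and rationality of the limit}
We call a rational point of $X_n$ \emph{split} if it splits completely under $\pi_1:X_m\to X_n$ for all $m>n$. Split points are regular.

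\subsection{Existence of split points}
We use the fact that a local field with finite residue field has only finitely many totally ramified separable extensions of given degree and given different exponent. This follows for example from Serre's mass formula \cite{Se}.

\begin{prop}\label{prop:split}
All but $o(d^n)$ of the rational points of $X_n$ are split.
\end{prop}

\begin{proof}
For a rational point $Q\in X_n$, put
$$\rho(Q)=\lim_{m\to\infty}d^{-m}\,\#\{P\in X_{n+m}(\Fq)\mid\pi_1(P)=Q\}.$$
The sequence is non-increasing and equals $1$ for $m=0$. Hence $0\leq\rho(Q)\leq1$, and $\rho(Q)=1$ exactly when $Q$ is split. Moreover
\begin{equation}\label{eq:rho}
\sum_{Q\in X_n(\Fq)}(1-\rho(Q))=N(F_n)-\nu d^n=o(d^n).
\end{equation}

Let $y=\pi_2(Q)\in X_0(\Fq)$. Let $K_Q$ and $K_y$ be the completions of $F_n$ and $F_0$ at $Q$ and $y$, so that $\sigma^n$ makes $K_Q$ a totally ramified separable extension of $K_y$. By \eqref{eq:tensor},
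$$K_Q\otimes_{F_n}F_{n+m}\cong K_Q\otimes_{K_y}(K_y\otimes_{F_0}F_m).$$
So $\rho(Q)$ depends only on $y$ and on the isomorphism class of $K_Q/K_y$. If $Q$ is regular, this extension has degree $\mu(y)$ by Lemma \ref{lem:index}, and different exponent $\mu(y)\beta(y)$ by \eqref{eq:beta}.

It follows that $\rho$ takes only finitely many values on the regular rational points of all the $X_n$ together. Hence there is $\eta>0$, independent of $n$, such that a regular rational point is either split or satisfies $1-\rho(Q)\geq\eta$. The proposition now follows from \eqref{eq:rho}, since only $o(d^n)$ points are not regular.
\end{proof}

Since $N(F_n)\geq\nu d^n$, this proves Theorem \ref{thm:structure} (3).

\subsection{The split locus}

\begin{prop}\label{prop:T}
Let $T\subset X_0(\Fq)$ be the set of images under $\pi_2$ of the split points of all the $X_n$, and put
$$D=\sum_{y\in T}\frac{1}{\mu(y)}\,y.$$

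(1) The divisor $D$ is invariant. In particular $\pi_1^{-1}(T)=\pi_2^{-1}(T)$ in $X_n$. We denote this set by $T_n$.

(2) Every point of $T_n$ is rational, and $\#T_n\geq d^n\deg D$.

(3) We have $\nu=\deg D$.
\end{prop}

\begin{proof}
Let $R\in X_m$ satisfy $x=\pi_1(R)\in T$, and put $y=\pi_2(R)\in X_0$. Choose a split point $Q$ with $\pi_2(Q)=x$ and a point $P$ joining $Q$ to $R$. Since $P$ lies over $Q$ under $\pi_1$, it is split. Hence $R=\pi_2(P)$ is rational and $y\in T$.

Let $e$ be the ramification index of $P$ over $R$. As $P$ is unramified over $Q$, we have $\mu(x)=e\cdot e_1(R)$. As $P$ is regular, we have $\mu(y)=e\cdot e_2(R)$. So $\pi_1^*D$ and $\pi_2^*D$ have the same coefficient at $R$. This shows that $\pi_1^*D\leq\pi_2^*D$. The two divisors have the same degree, so they are equal, which proves (1). We have seen that the points of $T_n$ are rational, and the bound in (2) follows from Lemma \ref{lem:index}.

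By (2) we have $\nu\geq\deg D$. Conversely, a split point of $X_n$ lies over some $y\in T$ with $e_2=\mu(y)$, so there are at most $d^n\deg D$ of them. Proposition \ref{prop:split} gives $\nu\leq\deg D$.
\end{proof}

\subsection{Rationality of the limit}

\begin{prop}\label{prop:rational}
The divisor $\Delta$ has rational coefficients.
\end{prop}

\begin{proof}
Choose a $\Q$-linear map $\R\to\Q$ which is the identity on $\Q$. Applying it to the coefficients of $\Delta$ gives a rational divisor $\Delta'$, which also satisfies \eqref{eq:Delta}. Then $\Delta-\Delta'$ is invariant. Since $\deg D=\nu>0$, Lemma \ref{lem:invariant divisor} shows that $\Delta-\Delta'$ is a real multiple of $D$. For $y\in T$, formula \eqref{eq:beta} at a split point over $y$ shows that $\beta(y)$ is rational. So $\Delta-\Delta'$ has coefficient $0$ at $y$, and $\Delta=\Delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
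By Lemma \ref{lem:degrees}, \eqref{eq:total} and Proposition \ref{prop:T} (3),
\begin{equation}\label{eq:limit}
\lambda=\frac{2\deg D}{2g_0-2+\deg\Delta}.
\end{equation}
This is rational by Proposition \ref{prop:rational}.
\end{proof}

\section{The invariant differential and the upper bound}
In this section we prove Theorem \ref{thm:inequality}. We put $\alpha=1+2/\lambda$ and write $\alpha=u/v$ with $u,v$ coprime positive integers.

\subsection{Construction of the differential}
A \emph{differential of weight $w$} on a curve is a non-zero rational section, over $k$, of the $w$-th power of the canonical bundle. For a separable map $\phi$ we have $\divi(\phi^*\Omega)=\phi^*\divi(\Omega)+w\Diff(\phi)$. A differential $\Omega$ on $X_0$ is \emph{invariant} if $\pi_1^*\Omega=\pi_2^*\Omega$ on $X_1$. We then also write $\Omega$ for its common pullback to any $X_n$.

\begin{prop}\label{prop:Omega}
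There is an invariant differential $\Omega$ on $X_0$ whose weight $w\geq1$ is prime to $p$. It has order $w(\alpha-1)$ at every regular point of $T_n$. In particular $p\nmid v$.
\end{prop}

\begin{proof}
By \eqref{eq:limit}, the rational divisor $E=(\alpha-1)D-\Delta$ has degree $2g_0-2$. Points of the Jacobian over $k$ are torsion, so for some $w\geq1$ there is a differential of weight $w$ with divisor $wE$. By \eqref{eq:Delta} and the invariance of $D$, its two pullbacks to $X_1$ have the same divisor. Their ratio is therefore a root of unity, and a power of this differential is invariant.

Now let $\Omega$ be an invariant differential of minimal weight $w\geq1$, and suppose that $p\mid w$. Write $\Omega=h\,(dz)^w$. Changing $z$ multiplies $h$ by a $p$-th power, so the $1$-form $dh/h$ depends only on $\Omega$, and its formation commutes with separable pullback. If $dh\neq0$, then $dh/h$ is an invariant differential of weight $1$. If $dh=0$, then $\Omega$ is the $p$-th power of a differential of weight $w/p$, which is invariant because $p$-th roots are unique. Both cases contradict minimality, so $p\nmid w$.

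By \eqref{eq:Delta}, the divisor $\divi(\Omega)-wE$ is invariant. It has degree $0$, so $\divi(\Omega)=wE$ by Lemma \ref{lem:invariant divisor}. Let $Q\in T_n$ be regular and put $y=\pi_1(Q)$. Then $e_1(Q)=\mu(y)$ and $\fkd_1(Q)=\mu(y)\beta(y)$, so
$$\ord_Q\Omega=w\mu(y)\Bigl(\frac{\alpha-1}{\mu(y)}-\beta(y)\Bigr)+w\mu(y)\beta(y)=w(\alpha-1).$$
Such points exist and this order is an integer, so $v$ divides $w$.
\end{proof}

We fix $\Omega$ and $w$ as in the proposition. Let $j\in\{1,\dotsc,p\}$ be congruent to $-\alpha$ modulo $p$.

\subsection{Local automorphisms}
Put $J_0=1$, and for $i\geq1$ put
$$J_i=u\,q^{n_i},\qquad n_i=\#\{l\geq1\mid l\equiv j\bmod p,\ vl<i\}.$$
There are $vj$ values of $i\geq1$ with $n_i=0$, and each positive value of $n_i$ is taken $vp$ times. Hence
\begin{equation}\label{eq:sum J}
\sum_{i\geq0}\frac1{J_i}=1+\frac1\alpha\Bigl(j+\frac p{q-1}\Bigr).
\end{equation}

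\begin{lem}\label{lem:local}
Let $\Omega_0=t^{w\alpha}f(t)(dt/t)^w$ with $f\in k[[t]]^\times$. Let $s^v=t$, and let $\omega_0$ be a $1$-form over $k((s))$ with $\omega_0^w=\Omega_0$. Let $G$ be the group, under composition, of the series $\varphi\in s\,k[[s]]^\times$ such that
$$\varphi^*\omega_0=\omega_0\qquad\text{and}\qquad\varphi(s)^v\in\Fq[[s^v]].$$
Then for each $i\geq0$, the elements of $G$ fall into at most $J_i$ classes modulo $s^{i+1}$.
\end{lem}

\begin{proof}
The case $i=0$ is trivial. The form $\omega_0$ is a unit times $s^u\,ds/s$, so $\varphi'(0)^u=1$ for all $\varphi\in G$. Hence the subgroup $G_1$ defined by $\varphi'(0)=1$ has index at most $u$.

Let $\varphi\in G_1$ be different from the identity, and write $\varphi(s)^v=\psi(t)$. Since $p\nmid v$, there are $l\geq1$ and $c\in\Fq^\times$ with
$$\psi(t)=t(1+ct^l+\cdots),\qquad\varphi(s)=s\bigl(1+v^{-1}c\,s^{vl}+\cdots\bigr).$$
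We have $\psi^*\Omega_0=\Omega_0$, which means
$$\Bigl(\frac\psi t\Bigr)^{w\alpha}\Bigl(\frac{t\psi'}\psi\Bigr)^w\frac{f(\psi)}{f(t)}=1.$$
Modulo $t^{l+1}$ the three factors are $1+w\alpha ct^l$, $1+wlct^l$ and $1$. As $p\nmid w$, it follows that $l\equiv-\alpha\equiv j\bmod p$.

Now filter $G_1$ by the subgroups $G_m=\{\varphi\in G\mid\varphi\equiv s\bmod s^{m+1}\}$. The coefficient of $s^{m+1}$ embeds $G_m/G_{m+1}$ in $\Fq$. We have shown that this quotient is trivial unless $m=vl$ with $l\equiv j\bmod p$. Thus $[G:G_i]\leq u\,q^{n_i}$.
\end{proof}

\subsection{The Kummer cover}
Write $\Omega=h\,(dz)^w$ with $h,z\in F_0k$. Choose a $w$-th root $\theta$ of $h$ in an algebraic closure of $Fk$, and put
$$\widetilde F_n=F_nk(\theta),\qquad\omega=\theta\,dz.$$
Let $\widetilde X_n$ be the smooth projective curve over $k$ with function field $\widetilde F_n$. The cover $\widetilde X_n\to X_n$ is cyclic. Its degree is non-increasing in $n$, and so equals a constant $r$ for all $n\geq N_0$, say. By Proposition \ref{prop:Omega}, its ramification index over a regular point of $T_n$ is $v$.

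Extend $\sigma$ to an embedding of $Fk(\theta)$ into the algebraic closure. Since $\Omega$ is invariant, we have $\sigma(\theta)=\zeta\theta\,dz/d\sigma(z)$ for a $w$-th root of unity $\zeta$. Hence $\sigma(\widetilde F_n)\subset\widetilde F_{n+1}$. For $N\geq N_0$ we obtain maps
$$\widetilde\pi_1,\widetilde\pi_2:\widetilde X_{N+n}\longrightarrow\widetilde X_N$$
of degree $d^n$ which lift $\pi_1,\pi_2$ and satisfy
\begin{equation}\label{eq:omega}
\widetilde\pi_2^*\omega=\zeta^n\,\widetilde\pi_1^*\omega.
\end{equation}

Fix a large $N\geq N_0$. Let $T^\circ$ be the set of regular points of $T_N$, put $\tau=\#T^\circ$, and let $\tau'$ be the number of non-regular points of $X_N$. By Proposition \ref{prop:T} and \eqref{eq:total n}, the ratio $\varepsilon_N=\tau'/\tau$ tends to $0$ as $N\to\infty$; we assume $\varepsilon_N<1$. Let $S\subset\widetilde X_N$ be the preimage of $T^\circ$, so that $\#S=\tau r/v$. Choose a local parameter $t_x\in F_N$ at each $x\in T^\circ$. At each $\xi\in S$ over $x$, choose a formal parameter $s_\xi$ with $s_\xi^v=t_x$.

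Let $Z_n\subset\widetilde X_N\times\widetilde X_N$ be the image of $(\widetilde\pi_1,\widetilde\pi_2)$. It is an integral curve whose two projections have the same degree $M_n$, and $\widetilde X_{N+n}\to Z_n$ has degree $d^n/M_n$. We have $M_n\geq[F_N\sigma^n(F_N):F_N]/r$, so the $M_n$ are unbounded by Lemma \ref{lem:unbounded}. Let $B_n$ be the number of formal branches of $Z_n$ at points of $S\times S$.

\begin{prop}\label{prop:branches}
(1) We have $(1-\varepsilon_N)M_n\#S\leq B_n\leq M_n\#S$.

(2) Each branch of $Z_n$ at $(\xi,\eta)\in S\times S$ is a graph $s_\eta=\varphi(s_\xi)$ with $\varphi\in s\,k[[s]]^\times$. For each $(\xi,\eta)$ and each $i\geq0$, these series fall into at most $J_i$ classes modulo $s^{i+1}$.
\end{prop}

\begin{proof}
(1) Branches correspond to points of the normalization of $Z_n$, which gives the upper bound. There are $d^n\tau$ points $P\in X_{N+n}$ with $\pi_1(P)\in T^\circ$. All of them have $\pi_2(P)\in T_N$ by Proposition \ref{prop:T} (1), and $\pi_2(P)$ is non-regular for at most $d^n\tau'$ of them. Each of these $P$ is a regular point of $T_{N+n}$, and so has $r/v$ preimages in $\widetilde X_{N+n}$. Thus at least $(1-\varepsilon_N)d^n\#S$ points of $\widetilde X_{N+n}$ map to $S\times S$. Dividing by $d^n/M_n$ gives the lower bound.

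(2) Let $\widetilde P\in\widetilde X_{N+n}$ map to the given branch, and let $P,x,y$ be the points below $\widetilde P,\xi,\eta$. The maps $\pi_1,\pi_2$ to $X_N$ are \'etale at $P$, because $x$ and $y$ are regular. They are defined over $\Fq$, and $P$ is rational by Proposition \ref{prop:T} (2). So near $P$ we have $t_y=\psi(t_x)$ with $\psi\in t\,\Fq[[t]]^\times$.

The points $\widetilde P,\xi,\eta$ have ramification index $v$ over $P,x,y$. Hence $\widetilde\pi_1$ and $\widetilde\pi_2$ are \'etale at $\widetilde P$, and the branch is the graph of an invertible series $\varphi$ with $\varphi(s)^v=\psi(s^v)$. Let $\varphi_1$ be the series of another branch at $(\xi,\eta)$. By \eqref{eq:omega}, the series $\varphi_1^{-1}\circ\varphi$ preserves the expansion of $\omega$ at $\xi$. Its $v$-th power lies in $\Fq[[s^v]]$. So it belongs to the group $G$ of Lemma \ref{lem:local}, where $\Omega_0$ is the expansion of $\Omega$ at $x$. All the series thus lie in one coset of $G$, and the lemma applies.
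\end{proof}

\subsection{Proof of Theorem \ref{thm:inequality}}
We use two standard facts about an integral curve $Z\subset C\times C$, where $C$ is a smooth projective curve of genus $g$ and both projections of $Z$ have degree $M$. First, the Castelnuovo--Severi inequality \cite[Exercise V.1.9]{Har} states that $Z\cdot Z\leq2M^2$. By adjunction, the arithmetic genus then satisfies
$$p_a(Z)\leq M^2+(2g-2)M+1.$$
Second, $p_a(Z)$ is the geometric genus plus the sum of the $\delta$-invariants of the singular points. The $\delta$-invariant of a point is at least the sum of the intersection numbers of the unordered pairs of distinct branches through it.

Keep $N$ fixed. Let $I_n$ be the sum of the intersection numbers of all ordered pairs of distinct branches of $Z_n$ passing through a common point of $S\times S$. The two facts give
\begin{equation}\label{eq:upper}
I_n\leq2M_n^2+O(M_n),
\end{equation}
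with an implied constant independent of $n$.

The intersection number of the graphs of $\varphi$ and $\varphi_1$ is $\ord_s(\varphi-\varphi_1)$. This is the number of $i\geq0$ for which $\varphi\equiv\varphi_1\bmod s^{i+1}$. For a given $i$, sort the $B_n$ branches by their center and their class modulo $s^{i+1}$. By Proposition \ref{prop:branches} (2) there are at most $(\#S)^2J_i$ classes. By Cauchy--Schwarz, the number of ordered pairs of distinct branches in a common class is at least $B_n^2/((\#S)^2J_i)-B_n$. Summing over $0\leq i<L$ and using Proposition \ref{prop:branches} (1), we obtain for every $L\geq1$
\begin{equation}\label{eq:lower}
I_n\geq(1-\varepsilon_N)^2M_n^2\sum_{i<L}\frac1{J_i}-LM_n\#S.
\end{equation}

Divide \eqref{eq:upper} and \eqref{eq:lower} by $M_n^2$, and let $n$ run through a sequence with $M_n\to\infty$. This gives
$$(1-\varepsilon_N)^2\sum_{i<L}\frac1{J_i}\leq2.$$
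The numbers $J_i$ do not depend on $N$. Letting $L\to\infty$ and then $N\to\infty$, we get $\sum_{i\geq0}1/J_i\leq2$. By \eqref{eq:sum J} this says that
$$\alpha\geq j+\frac p{q-1}.$$
Together with Proposition \ref{prop:Omega}, this proves Theorem \ref{thm:inequality}, and hence Theorem \ref{thm:main} (2). \qed

\end{document}
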